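\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathcal M}
\newcommand{\XX}{\mathcal X}
\newcommand{\WW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\fC}{\mathfrak C}
\newcommand{\sG}{\mathsf G}
\newcommand{\sA}{\mathsf A}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\dot\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Er}{\mathrm{Er}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}

\title[CLTs up to and on the AT line]{Central Limit Theorems for the Energy Density up to and on the de Almeida--Thouless Line}
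\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove quenched and quenched average central limit theorems for the energy and magnetization of the Sherrington--Kirkpatrick model with non-zero external field in the whole replica symmetric phase, including its critical boundary, the de Almeida--Thouless line. The quenched average Wasserstein error for the energy is $O(N^{-1/2})$ inside the phase and has exact order $N^{-1/6}$ on the line. The main step is to show that on the line every $L^p$ norm of the centered overlap has order $N^{-1/3}$. For this we combine a second order cavity expansion with stochastic localization.
\end{abstract}

\maketitle

\section{Introduction}

At high temperature the macroscopic observables of a mean field spin glass have Gaussian fluctuations. Proofs of this fact usually start from the concentration of the overlap at scale $N^{-1/2}$. In this paper we show that the central limit theorem for the energy holds all the way to the phase transition, and also at the transition, where that concentration fails.

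We work with the Sherrington--Kirkpatrick (SK) model. For $\sigma\in\{-1,1\}^N$ and independent standard Gaussians $g_{ij}=g_{ji}$, $i<j$, put
\[
E_N(\sigma)=\frac1{\sqrt N}\sum_{i<j}g_{ij}\sigma_i\sigma_j,\qquad
M_N(\sigma)=\frac1N\sum_i\sigma_i,\qquad H_N=\beta E_N+hNM_N .
\]
The Gibbs measure is proportional to $e^{H_N}$, so the inverse temperature has been absorbed into the field $h$. Throughout, $\beta>0$ and $h>0$ are fixed. With $z$ a standard Gaussian, let $q$ be the unique solution \cite[Proposition 1.3.8]{Tal} of
\[
q=\E\tanh^2Y,\qquad Y=h+\beta\sqrt q\,z,
\]
and set
\[
\alpha=\alpha(\beta,h)=\beta^2\,\E\sech^4Y .
\]
The curve $\alpha=1$ is the de Almeida--Thouless (AT) line \cite{AT}. The replica symmetric formula for the free energy holds when $\alpha\le1$, by a theorem of Lopatto \cite{Lop}, and fails when $\alpha>1$, by a theorem of Toninelli \cite{Ton}.

Write $\la\cdot\ra$ for the Gibbs average over independent replicas $\sigma^1,\sigma^2,\dots$, write $\nu=\E\la\cdot\ra$ for the quenched average, and let $R_{ab}=\sigma^a\cdot\sigma^b/N$. With $q_1=\E\tanh Y$, the observables of interest are
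\[
\EE=\frac{E_N}{\sqrt N}-\frac{\beta\sqrt N}2(1-q^2),\qquad \MM=\sqrt N(M_N-q_1).
\]
For $h=0$ and $\beta<1$ the energy was treated by Comets and Neveu \cite{CN}. Our starting point is the following result in non-zero field.

\begin{proposition}[Chatterjee and Crawford \cite{CC}]\label{P:CC}
Assume that
\begin{equation}\label{Eq:HT}
\nu\big((R_{12}-q)^6\big)\le CN^{-3}
\end{equation}
and that certain explicit matrices $Id-\beta^2\mathfrak A$ are invertible. Both assumptions hold for small $\beta$. Let $X$ be the centered and scaled total energy. Then the law of $X$ under $\nu$ is within Wasserstein distance $CN^{-1/2}$ of a Gaussian. Moreover, the quenched law of $X-\la X\ra$ converges in probability to a Gaussian, and $\la X\ra$ converges in law to a Gaussian.
\end{proposition}

The closest later work is that of Kusuoka and Nakajima \cite{KN}. In the open region $\alpha<1$ they prove that $\nu((R_{12}-q)^2)\le C/N$, together with a central limit theorem for the overlap. Their estimates make an extension of Proposition \ref{P:CC} to $\alpha<1$ natural, but they degenerate as $\alpha\uparrow1$. At the zero field critical point $(\beta,h)=(1,0)$, Du and Huang \cite{DH} proved Talagrand's conjecture that the overlap has order $N^{-1/3}$. Their proof is a comparison with the spherical model and uses the rotational invariance available at $h=0$. On the AT line with $h>0$ the same exponent is expected from finite size scaling (see \cite{FSS}), but we know of no earlier proof.

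We replace both assumptions of Proposition \ref{P:CC} by the single condition $\alpha\le1$, and we give a rate in each of the three limit theorems. The main novelty is the case $\alpha=1$. There we determine the order of the overlap, which shows that \eqref{Eq:HT} is false, and we find the exact rate of convergence under $\nu$.

The rest of this section fixes notation and states the results. Section \ref{S:Prelim} sets up the cavity method, and Section \ref{S:Overlap} proves the overlap estimate. Section \ref{S:Stein} derives the Stein identity, from which Section \ref{S:Full} deduces the limit theorems and their sharpness. Supporting calculations are collected in Section \ref{S:Proofs}.

\subsection{Notations}
Constants $c,C>0$ do not depend on $N$ and may change at each occurrence. We write $\|\cdot\|_p$ for the norm of $L^p(\nu)$, $z_\sigma$ for a centered Gaussian of variance $\sigma^2$, and
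\[
\WW_1(U,V)=\sup_{\mathrm{Lip}(u)\le1}|\E u(U)-\E u(V)|.
\]
Put $Q_{ab}=R_{ab}-q$ for $a\ne b$, and $Q_{aa}=0$. The two relevant scales are
\[
r_N=\begin{cases}N^{-1/2},&\alpha<1,\\ N^{-1/3},&\alpha=1,\end{cases}
\qquad\qquad
\delta_N=\sqrt N\,r_N^2=\begin{cases}N^{-1/2},&\alpha<1,\\ N^{-1/6},&\alpha=1.\end{cases}
\]
Let $\tau=\tanh Y$ and $\chi=\sech^2Y$. Primes on these functions denote derivatives in $Y$. For $\alpha\le 1$ we have
\begin{equation}\label{Eq:theta}
\theta:=1+\tfrac12\beta^2\,\E\chi''=1-\alpha+2\beta^2\,\E[\tau^2\chi]>0 .
\end{equation}

The limiting covariances are most easily written with a symbol $\iota$ satisfying $\iota^2=0$. Let
\begin{gather*}
\sG_{11}=(1-\iota)\E\chi+\iota(1-q_1^2),\qquad
\sG_{12}=\sG_{21}=(1-\iota)\E\chi'-\iota q_1(1-q),\\
\sG_{22}=(1-\iota)\E\chi''-\iota(1-q)^2,\qquad
\sA=\tfrac12\beta^2(1+\iota/2),\qquad \Theta=1+\sA\sG_{22}.
\end{gather*}
The constant term of $\Theta$ is $\theta$, so $\Theta$ is invertible. Define real $2\times2$ matrices $\fC_Q,\fC_D$ by
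\begin{equation}\label{Eq:C}
\fC_Q+\iota\,\fC_D=
\begin{pmatrix}
\frac12(1-q^2+\iota q^2)+\beta^2q^2\sG_{22}\Theta^{-1}&\beta q\,\sG_{12}\Theta^{-1}\\[1mm]
\beta q\,\sG_{12}\Theta^{-1}&\sG_{11}-\sA\sG_{12}^2\Theta^{-1}
\end{pmatrix}.
\end{equation}
Fix $w\in\R^2\setminus\{0\}$ and put
\[
X=w\cdot(\EE,\MM),\qquad \sigma_Q^2=w\cdot\fC_Qw,\qquad\sigma_D^2=w\cdot\fC_Dw,\qquad\sigma_A^2=\sigma_Q^2+\sigma_D^2 .
\]
The total energy $H_N$ corresponds to $w=(\beta,h)$.

\subsection{Results}
We begin with the estimate that takes the place of \eqref{Eq:HT}.

\begin{theorem}\label{T:Overlap}
Suppose that $\alpha\le1$. For each $p\ge1$ and all large $N$,
\[
c_p\,r_N\le\|R_{12}-q\|_p\le C_p\,r_N .
\]
\end{theorem}

For $\alpha<1$ this is essentially contained in \cite{KN}. The new case is $\alpha=1$. Our main result is the following.

\begin{theorem}\label{T:Full}
Suppose that $\alpha\le1$. Then $\sigma_Q^2>0$, $\sigma_D^2\ge0$, and:
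\begin{enumerate}
\item Under the quenched average measure $\nu$,
\[
\WW_1(X,z_{\sigma_A})\le C\delta_N .
\]
\item Under the quenched Gibbs measure,
\[
\E\sup_{x\in\R}\big|\la\mathbf 1\{X-\la X\ra\le x\}\ra-\mathbb P(z_{\sigma_Q}\le x)\big|\le C\delta_N^{1/3}.
\]
\item Under the law of the couplings, $\WW_1(\la X\ra,z_{\sigma_D})\le CN^{-c}$.
\end{enumerate}
\end{theorem}

Both the rate in (1) and the range of temperatures are sharp, in the following sense.

\begin{theorem}\label{T:Sharp}\leavevmode
\begin{enumerate}
\item If $\alpha=1$, then
\begin{equation}\label{Eq:mean}
\nu(X)=-\tfrac14\beta^2\sqrt N\,\nu(Q_{12}^2)\;w\cdot\nabla\alpha(\beta,h)+O(N^{-1/2}).
\end{equation}
Hence $\WW_1(X,z_{\sigma_A})\ge cN^{-1/6}$ for large $N$ whenever $w\cdot\nabla\alpha\neq0$. This condition holds at every point of the line for $w=(\beta,h)$, $(1,0)$ and $(0,1)$.
\item If $\alpha<1$ and $X=\MM$, then $\WW_1(X,z_{\sigma_A})\ge cN^{-1/2}$.
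\item Fix $h$ and $\beta_1$. If $\nu(\EE)=o(\sqrt N)$ for almost every $\beta<\beta_1$, then $\alpha(\beta_1,h)\le1$. Thus Theorem \ref{T:Full} (1) cannot hold on an interval $(0,\beta_1]$ that extends past the AT line.
\end{enumerate}
\end{theorem}

As in \cite{CC}, the limit theorems come from an approximate integration by parts formula for several replicas. Let $\XX^a=(\EE(\sigma^a),\MM(\sigma^a))$ and $\XX=(\XX^1,\dots,\XX^n)$. For $F:\R^{2n}\to\R$ with locally Lipschitz gradient, let $\nabla_aF$ be the gradient in the $a$th pair of variables, and let
\[
\|F\|_*=\operatorname*{ess\,sup}_x\frac{|F(x)|+|\nabla F(x)|+|\nabla^2F(x)|}{1+|x|}.
\]

\begin{theorem}\label{T:Stein}
Suppose that $\alpha\le1$. There is $C=C(\beta,h)$ such that for all $n$, all $a\le n$ and all $F$,
\[
\Big|\nu\big(\XX^aF(\XX)\big)-\fC_Q\,\nu\big(\nabla_aF(\XX)\big)-\fC_D\sum_{b=1}^n\nu\big(\nabla_bF(\XX)\big)\Big|\le Cn^C\|F\|_*\,\delta_N .
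\]
\end{theorem}

\begin{remark}
We do not claim that the exponents in Theorem \ref{T:Full} (2) and (3) are optimal. Theorem \ref{T:Sharp} concerns the replica symmetric centering, which is the one used in \cite{CC}. The fluctuations of the energy about its true mean when $\alpha>1$ are not addressed here.
\end{remark}

\noindent\textit{Sketch of the critical overlap estimate.}
When $\alpha=1$ the linear term of the cavity equation cancels in one direction, and the quadratic term has no evident sign. Suppose that the overlap fluctuates on a scale $s\gg N^{-1/3}$. We observe a Gibbs sample through a Gaussian channel of strength $\lambda$ and draw a \emph{family} of replicas from the posterior. If $\lambda\ll s^2$, the observation does not disturb the quadratic cavity equation. For suitable $\lambda\gg1/(Ns)$, the members of a family are indistinguishable at scale $s$. These two requirements are compatible precisely because $Ns^3\gg1$. Each family then acts as a single point, whose self-overlap also enters the cavity equations. The resulting equations can be combined into non-negative terms, and they force all overlaps to be $o(s)$, a contradiction.

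The Gaussian channel is Eldan's stochastic localization \cite{El}, in the form given in \cite{EM}, and its use to reduce correlations comes from those works. The cavity method at the zero field critical point appears in \cite[Section 11.7]{Tal}. The two quadratic terms that we meet correspond to the cubic couplings of replica field theory \cite{BR}.

\section{Preliminaries}\label{S:Prelim}

We assume $\alpha\le1$ from now on, except in the proof of Theorem \ref{T:Sharp} (3). For $q\le u\le1$ let $Y_u=Y+\beta\sqrt{u-q}\,z'$, where $z'$ is an independent standard Gaussian. With $\E'$ the expectation in $z'$, put
\[
\E_uf=\E\,\frac{\E'[f(Y_u)\cosh Y_u]}{\E'\cosh Y_u}.
\]

\begin{proposition}[{Lopatto \cite[Theorem 1.1 and Section 4]{Lop}}]\label{P:Lop}\leavevmode
\begin{enumerate}
\item[(a)] $N^{-1}\E\log\sum_\sigma e^{H_N(\sigma)}\to\mathcal P:=\E\log(2\cosh Y)+\frac14\beta^2(1-q)^2$.
\item[(b)] $\E_u\tanh^2<u$ for $q<u\le1$.
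\item[(c)] If $\beta^2(1-q)>1$, then $\E_u\sech^4\le e^{-\beta^2(u-q)/2}\,\E\chi^2$ for $q\le u\le1$.
\end{enumerate}
\end{proposition}

When $\beta^2(1-q)\le1$, part (b) is stated in \cite{Lop} with a weak inequality. It is strict because $\frac d{du}\E_u\tanh^2=\beta^2\E_u\sech^4<\beta^2(1-\E_u\tanh^2)\le\beta^2(1-q)$.

If $\alpha=1$, then $\beta^2(1-q)=\beta^2\E\chi>1$. Differentiating (c) at $u=q$ shows that
\[
\E\big[\tfrac12(\chi^2)''+\tau(\chi^2)'\big]=\E[4\tau^2\chi^2-2\chi^3]<0 .
\]
Thus, on the AT line,
\begin{equation}\label{Eq:kappa}
\kappa:=\frac{2\,\E[\tau^2\chi^2]}{\E\chi^3}\in(0,1).
\end{equation}

\subsection{Families of replicas}
Let $0\le\lambda\le1$, let $\gamma_\lambda$ be the centered Gaussian law on $\R^N$ with covariance $\lambda\,Id$, and let $Z_y=\sum_\sigma e^{H_N(\sigma)+y\cdot\sigma}$. Given the couplings, a \emph{family} is generated as follows. Draw $y$ from the probability measure $e^{-\lambda N/2}(Z_y/Z_0)\gamma_\lambda(dy)$. Then draw the members independently from $e^{H_N(\sigma)+y\cdot\sigma}/Z_y$. The joint law of $n$ members is
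\begin{equation}\label{Eq:family}
\int\frac{e^{-\lambda N/2}}{Z_0\,Z_y^{\,n-1}}\prod_{a=1}^ne^{H_N(\sigma^a)+y\cdot\sigma^a}\,\gamma_\lambda(dy).
\end{equation}
We take infinitely many families, independent given the couplings, and still write $\nu$ for the overall expectation. Members of family $i$ are labelled $i,i',\dots$. By \eqref{Eq:family} with $n=1$, the replicas $\sigma^1,\sigma^2,\dots$ are ordinary Gibbs replicas for every $\lambda$. When $\lambda=0$, all replicas are.

Let $m=\la\sigma\ra$, and let $m_i$ be the mean of a member of family $i$ given the couplings and the field $y$ of that family. Put
\[
T=\frac{(\sigma^1-m_1)\cdot(\sigma^{1'}-m_1)}N,\qquad s_p=\|Q_{12}\|_p+\|Q_{11'}\|_p+\frac1N ,
\]
with the convention that $s_p^p=1$ for $p\le0$. Applying $\partial_\lambda+\frac12\Delta_y$ to the integrand in \eqref{Eq:family} with $n=2$ multiplies it by
\[
-\tfrac N2+\tfrac12|\sigma^1+\sigma^{1'}-m_1|^2-\tfrac12(N-|m_1|^2)=NT .
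\]
Hence, for a bounded function $f$ of $\sigma^1,\sigma^{1'}$ and the couplings,
\begin{equation}\label{Eq:loc}
\frac d{d\lambda}\nu(f)=N\nu(fT).
\end{equation}

The only a priori information that we need is qualitative.

\begin{lemma}\label{L:Tail}
For each $\eta>0$ there are $c,C$ such that $\nu(|Q_{12}|\ge\eta)\le Ce^{-cN}$. Consequently, if $\lambda=\lambda_N\to0$, then $s_{p+1}^{p+1}=o(s_p^p)$ for every integer $p\ge0$.
\end{lemma}

\subsection{Replica sums}
Suppose that the labels other than $b$ in some expression lie in a finite set $A$. Suppose that $A$ meets $r$ families, in $n_1,\dots,n_r$ members. Under $\nu$, a sum over $b$ with no upper limit will mean
\begin{equation}\label{Eq:sum}
\sum_bf_b:=\sum_{b\in A}f_b+\sum_{j=1}^r(1-n_j)f_{b_j}-rf_{b_*},
\end{equation}
where $b_j$ is a new member of the $j$th of these families and $b_*$ belongs to a new family. Iterated sums are evaluated from the outside in, with $A$ enlarged at each step. A restriction such as $b\ne a$ removes the corresponding term.

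These sums obey the usual rules for finite sums, and their value under $\nu$ does not depend on the choice of $A$. To see this, take ordinary sums over $P$ families of $P'$ members each. By symmetry the expectation is a polynomial in $(P,P')$, since the three kinds of term in \eqref{Eq:sum} occur $1$, $P'-n_j$ and $(P-r)P'$ times. Our convention is the value of this polynomial at $(P,P')=(0,1)$.

In particular $\sum_b1=0$, and each family that meets $A$ has total weight one. So if $f$ depends only on the family, and families $1,\dots,r$ are in use, then \eqref{Eq:sum} becomes
\[
\sum_jf_j:=f_1+\dots+f_r-rf_{r+1}.
\]

\subsection{The cavity expansion}
Let $\ell_i=N^{-1/2}\sum_{j\ne i}g_{ij}\sigma_j$ be the local fields. Put $\ep_a=\sigma^a_N$, and $Q^-_{ab}=Q_{ab}-\ep_a\ep_b/N$ for $a\neq b$. Define $\nu_t$ in the same way as $\nu$, but with the term $\beta\sigma_N\ell_N$ of $H_N$ replaced by
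\[
\beta\sigma_N\big(\sqrt t\,\ell_N+\sqrt{(1-t)q}\,z\big).
\]
Let
\[
L_a=\sum_bQ_{ab},\qquad L=\sum_aL_a,\qquad \cS=\frac12\sum_{a\ne b}\ep_a\ep_bQ_{ab},
\]
and let $\cS^-$ be the same as $\cS$ with $Q^-$ in place of $Q$.

By \eqref{Eq:family}, differentiating the law of the replicas with respect to $H_N$ in a direction $f$ inserts the factor $\sum_bf(\sigma^b)$. Gaussian integration by parts therefore gives the usual cavity formula
\begin{equation}\label{Eq:cav}
\frac d{dt}\nu_t(F)=\beta^2\nu_t(F\cS^-)
\end{equation}
for functions $F$ of finitely many replicas and of $(g_{ij})_{i,j<N}$. The diagonal terms drop out because $\sum_a1=0$. Since overlaps are bounded, Gronwall's inequality gives
\begin{equation}\label{Eq:compare}
C^{-1}\nu(F)\le\nu_t(F)\le C\nu(F)\qquad\text{if }F\ge0,
\end{equation}
where $C$ depends only on $\beta$ and on the number of replicas in $F$.

Let $I$ denote expectation over spins $\ep_a$ which, given $Y$, are independent with mean $\tau$. Overlaps inside $I[\,\cdot\,]$ are treated as constants. Under $\nu_0$ the last spins are independent of the other spins and of the couplings. A Taylor expansion in $y_N$ in \eqref{Eq:family} shows that their law is within $O(\lambda)$ of $I$.

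Put $\de_a=\ep_a-\tau$. Given $Y$, its first three moments are $0$, $\chi$ and $-2\tau\chi$. We have
\begin{equation}\label{Eq:split}
\cS=\tfrac12\tau^2L+\tau\sum_a\de_aL_a+\dot\cS,\qquad\text{where }\ \dot\cS=\frac12\sum_{a\ne b}\de_a\de_bQ_{ab}.
\end{equation}
A product of the $\de$'s has conditional mean zero if some label occurs exactly once. Hence, for $a\ne b$,
\begin{align}
I[\de_a\de_b\cS]&=\E[\chi^2]\,Q_{ab},\label{Eq:I1}\\
I[(\ep_a\ep_b-q)\cS]&=\E[\chi^2]\,Q_{ab}+\E[\tau^2\chi](L_a+L_b)+\tfrac12(\E\tau^4-q^2)L,\label{Eq:I2}\\
\tfrac12I[\de_a\de_b\dot\cS^2]&=\E[\chi^3]\Big(\kappa Q_{ab}^2+\sum_{c\ne a,b}Q_{ac}Q_{bc}\Big),\label{Eq:I3}
\end{align}
where $\kappa$ is the ratio in \eqref{Eq:kappa}.

\begin{lemma}\label{L:Cav}
Let $F$ be a homogeneous polynomial of degree $d$ in the $Q_{ab}$. Let $\phi$ be a function of finitely many $\ep_a$ with $I[\phi]=0$, and let $\bar\phi=N^{-1}\sum_{i=1}^N\phi((\sigma_i^a)_a)$. Put
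\[
\Er_j(d)=s_{d+j+1}^{d+j+1}+\lambda s_d^d+N^{-1}s_{d-1}^{d-1}.
\]
Then, uniformly in $N$ and $\lambda$,
\begin{align}
\nu(F\bar\phi)&=\beta^2\nu(F\,I[\phi\cS])+O(\Er_1(d)),\label{Eq:first}\\
\nu(FL_a)&=O(\Er_1(d)),\label{Eq:GG}\\
\nu(F\bar\phi)&=\beta^2\nu(F\,I[\phi\cS])+\tfrac12\beta^4\nu(F\,I[\phi\dot\cS^2])+O(\Er_2(d)).\label{Eq:second}
\end{align}
\end{lemma}

Equation \eqref{Eq:GG} is a Ghirlanda--Guerra identity \cite{GG} at the scale of the fluctuations. Lemmas \ref{L:Tail} and \ref{L:Cav} are proved in Section \ref{S:Proofs}.

\section{The Fluctuations of the Overlap}\label{S:Overlap}

This section proves Theorem \ref{T:Overlap}. Most of the work is the upper bound for $\alpha=1$, which we prove by contradiction. Fix an even $p\ge4$ and put $\varrho=\|Q_{12}\|_p$, which does not depend on $\lambda$. In Lemmas \ref{L:Choice}--\ref{L:Diag} we assume that
\begin{equation}\label{Eq:contra}
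\alpha=1\quad\text{and}\quad N\varrho^3\to\infty\ \text{ along a subsequence.}
\end{equation}
All limits are taken along this subsequence. We write $s=s_p$, so that $s\ge\varrho$.

\begin{lemma}\label{L:Choice}
There is a choice of $\lambda=\lambda_N=o(\varrho^2)$ for which $\|T\|_p=o(s)$.
\end{lemma}

\begin{proof}
Let $\hat T=(\sigma^1-m)\cdot(\sigma^{1'}-m)/N$. This is a conditional expectation of $Q_{11'}-Q_{12}-Q_{1'3}+Q_{23}$, so $\|\hat T\|_p\le4s$. We first show that
\begin{equation}\label{Eq:coerce}
\nu(\hat T^{p-1}T)\ge c\,\nu(T^p).
\end{equation}
Condition on the couplings and on $y$. The vectors $\xi=(\sigma^1-m_1)/\sqrt N$ and $\xi'=(\sigma^{1'}-m_1)/\sqrt N$ are then i.i.d.\ and centered. Write $(m_1-m)/\sqrt N=b\mathbf u$ with $|\mathbf u|=1$, and put $x=\xi\cdot\mathbf u$ and $x'=\xi'\cdot\mathbf u$. Let $T_\perp$ be the inner product of the components of $\xi,\xi'$ orthogonal to $\mathbf u$. Then
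\[
T=T_\perp+xx',\qquad\hat T=T_\perp+(x+b)(x'+b).
\]
Each term in the binomial expansion of $\hat T^{p-1}T$ has the form $f(\xi)\cdot f(\xi')$ for a tensor valued $f$, so its conditional mean is non-negative. Keeping two terms, we see that the conditional mean of $\hat T^{p-1}T$ is at least
\[
\E T_\perp^p+\big(\E[x(x+b)^{p-1}]\big)^2 .
\]
Since $x$ is centered and $p$ is even,
\[
\E[x(x+b)^{p-1}]=\E\big[x\big((x+b)^{p-1}-b^{p-1}\big)\big]\ge2^{2-p}\,\E x^p .
\]
As $\E T^p\le2^{p-1}(\E T_\perp^p+(\E x^p)^2)$, this proves \eqref{Eq:coerce}.

Now let $J(\lambda)=\varrho^{p-1}+\nu(\hat T^{p-1})$. By the same positivity, $\varrho^{p-1}\le J\le Cs^{p-1}$. Put $\eta=(N\varrho^3)^{-1/(2p+2)}$, which tends to zero. Suppose that $\|T\|_p>\eta s$ for all $\lambda\in[0,\eta\varrho^2]$. On this interval \eqref{Eq:loc} and \eqref{Eq:coerce} give $J'\ge cN\eta^pJ^{p/(p-1)}$, that is,
\[
-\frac d{d\lambda}J^{-1/(p-1)}\ge cN\eta^p .
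\]
Integrating yields $\varrho^{-1}\ge cN\eta^{p+1}\varrho^2$, or $(N\varrho^3)^{1/2}\le C$. This is false for large $N$.
\end{proof}

We fix this $\lambda$. By Lemma \ref{L:Tail} and \eqref{Eq:contra},
\begin{equation}\label{Eq:small}
\Er_1(p-1)+\Er_2(p-2)=o(s^p).
\end{equation}
For families $i,j$, possibly equal, let
\[
K_{ij}=\frac{m_i\cdot m_j}N-q,\qquad k_i=K_{ii}.
\]
By Jensen's inequality $\|K_{ij}\|_p\le s$. The next lemma says that each family acts as a single point.

\begin{lemma}\label{L:Point}
If $a\ne b$ are members of families $i$ and $j$, then $\|Q_{ab}-K_{ij}\|_p=o(s)$.
\end{lemma}

\begin{proof}
If $\xi,\zeta$ are independent random vectors with independent copies $\xi',\zeta'$, then
\[
\E(\xi\cdot\zeta)^p=\E\xi^{\otimes p}\cdot\E\zeta^{\otimes p}\le\big(\E(\xi\cdot\xi')^p\,\E(\zeta\cdot\zeta')^p\big)^{1/2}.
\]
Apply this conditionally on the couplings and the fields $y$, and then use the Cauchy--Schwarz inequality. For any replica $c\ne1$ we get
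\[
\|(\sigma^1-m_1)\cdot(\sigma^c-m)/N\|_p\le\|T\|_p^{1/2}\|\hat T\|_p^{1/2}=o(s).
\]
Let $\Delta=(\sigma^1-\sigma^{1'})\cdot m/N$. It follows that $\|Q_{1c}-Q_{1'c}-\Delta\|_p=o(s)$ for every $c\ne1,1'$. Now
\[
L_1-L_{1'}=\sum_{c\ne1,1'}(Q_{1c}-Q_{1'c}),\qquad\sum_{c\ne1,1'}1=-2 .
\]
So \eqref{Eq:GG} with $F=(Q_{12}-Q_{1'2})^{p-1}$ gives $-2\nu(\Delta^p)=o(s^p)$.

Thus replacing a replica by another member of its family changes an overlap by $o(s)$ in $L^p$. In particular $\|Q_{ab}-Q_{\tilde a\tilde b}\|_p=o(s)$, where $\tilde a\ne\tilde b$ are new members of families $i$ and $j$. Averaging over these two replicas finishes the proof.
\end{proof}

Let $U,V$ be homogeneous expressions of degree $e\in\{1,2\}$ in the $K_{ij}$, possibly containing sums over families. We write $U\simeq V$ if $\nu(F(U-V))=o(s^p)$ for every fixed homogeneous polynomial $F$ of degree $p-e$ in the $K_{ij}$, diagonal entries included. Such relations may be summed over an index, and a relation of degree one may be multiplied by any $K_{ij}$. Put
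\[
D_i=\sum_{j\ne i}K_{ij}^2 .
\]

\begin{lemma}\label{L:Eq}
We have
\begin{gather}
\sum_{j\ne1}K_{1j}\simeq0,\label{Eq:lin}\\
D_1+D_2-2\sum_{j\ne1,2}K_{1j}K_{2j}-2\kappa K_{12}^2\simeq(1-\kappa)(k_1^2+k_2^2).\label{Eq:quad}
\end{gather}
\end{lemma}

\begin{proof}
By Lemma \ref{L:Point} and H\"older's inequality, we may pass between $Q$'s and $K$'s in any monomial of degree $p$ at a cost $o(s^p)$. In $L_1$, the members of family $1$ other than replica $1$ have total weight zero. So \eqref{Eq:lin} follows from \eqref{Eq:GG} and \eqref{Eq:small}.

Next apply \eqref{Eq:second} with $d=p-2$ and
\[
\phi=(\ep_1-\ep_2)(\ep_{1'}-\ep_{2'})=(\de_1-\de_2)(\de_{1'}-\de_{2'}).
\]
By \eqref{Eq:I1}, $\beta^2I[\phi\cS]=\alpha\bar\phi=\bar\phi$, so the first order term cancels the left side. By \eqref{Eq:I3}, what remains is
\[
\nu\big(F\,(V_{11'}+V_{22'}-V_{12'}-V_{21'})\big)=o(s^p),\qquad V_{ab}=\kappa Q_{ab}^2+\sum_{c\ne a,b}Q_{ac}Q_{bc}.
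\]
In $V_{11'}$ the remaining members of family $1$ have total weight $-1$. So $V_{11'}$ may be replaced by $(\kappa-1)k_1^2+D_1$, and similarly for $V_{22'}$. In $V_{12'}$ and $V_{21'}$ the remaining members of each of the families $1$ and $2$ have total weight zero. So both may be replaced by $\kappa K_{12}^2+\sum_{j\ne1,2}K_{1j}K_{2j}$. This gives \eqref{Eq:quad}.
\end{proof}

The next step uses $\kappa<1$.

\begin{lemma}\label{L:Diag}
We have $\|k_1\|_p=o(s)$ and $D_1\simeq0$.
\end{lemma}

\begin{proof}
Let $D=\sum_iD_i$ and $\Sigma=\sum_ik_i^2$. By \eqref{Eq:lin},
\[
\sum_{i\ne1}\sum_{j\ne1,i}K_{1j}K_{ij}=\sum_{j\ne1}K_{1j}\Big(\sum_{i\ne j}K_{ij}-K_{1j}\Big)\simeq-D_1 .
\]
Replace the index $2$ in \eqref{Eq:quad} by $i$ and sum over $i\ne1$. Since $\sum_{i\ne1}1=-1$, we obtain
\[
D-2\kappa D_1\simeq(1-\kappa)(\Sigma-2k_1^2).
\]
Summing over the remaining index gives $D\simeq\rho\Sigma$, where $\rho=(1-\kappa)/\kappa$ is positive by \eqref{Eq:kappa}. Substituting back,
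\begin{equation}\label{Eq:D}
D_1\simeq\rho k_1^2+\tfrac12\rho^2\Sigma .
\end{equation}
Test this against $F=k_1^{p-2}$. Only one family is in use, so $D_1$ becomes $-K_{12}^2$ and $\Sigma$ becomes $k_1^2-k_2^2$. Thus
\[
\nu(k_1^{p-2}K_{12}^2)+\rho\,\nu(k_1^p)+\tfrac12\rho^2\big(\nu(k_1^p)-\nu(k_1^{p-2}k_2^2)\big)=o(s^p).
\]
All three terms are non-negative, the last by H\"older's inequality. Hence $\nu(k_1^p)=o(s^p)$, and \eqref{Eq:D} gives $D_1\simeq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Overlap}]
\emph{Upper bound for $\alpha=1$.} Assume \eqref{Eq:contra}. Put
\[
d_{ij}=\frac{|m_i-m_j|^2}{2N}=\frac{k_i+k_j}2-K_{ij},\qquad(x,u,v)=(d_{12},d_{13},d_{23}).
\]
By Lemmas \ref{L:Point} and \ref{L:Diag}, $\|d_{ij}+K_{ij}\|_p=o(s)$ and $\|Q_{11'}\|_p=o(s)$. Since also $1/N=o(s)$, we have $\|x\|_p=(1+o(1))s$. Test the relations \eqref{Eq:lin}, $D_1\simeq0$ and \eqref{Eq:quad} against powers of $K_{12}$. Up to errors $o(s^p)$, they give respectively
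\begin{equation}\label{Eq:three}
\nu(x^{p-1}u)=\tfrac12\nu(x^p),\qquad\nu(x^{p-2}u^2)=\tfrac12\nu(x^p),\qquad\nu(x^{p-2}uv)=\tfrac\kappa2\nu(x^p).
\end{equation}
Consider the homogeneous polynomials of degree $p$
\begin{align*}
W&=xu(x-u)(x^{p-3}-u^{p-3})+xv(x-v)(x^{p-3}-v^{p-3}),\\
V&=x^{p-2}(x-u)(x-v).
\end{align*}
The triple $(x,u,v)$ is exchangeable, so \eqref{Eq:three} implies
\begin{equation}\label{Eq:WV}
\nu(W)=o(s^p),\qquad\nu(V)=\big(\tfrac\kappa2+o(1)\big)s^p .
\end{equation}

The triple lies in the closed cone $\{x,u,v\ge0,\ \sqrt x\le\sqrt u+\sqrt v\}$, on which $W\ge0$. At a point of this cone where $W=0$, either $x=0$, or else $u,v\in\{0,x\}$ and they are not both zero. In both cases $V=0$. By compactness and homogeneity, for each $\eta>0$ there is $C_\eta$ such that
\[
|V|\le\eta(x^p+u^p+v^p)+C_\eta W
\]
on the cone. Hence $\nu(V)=o(s^p)$, which contradicts \eqref{Eq:WV} because $\kappa>0$. So $N\varrho^3$ is bounded for every even $p\ge4$, and the upper bound follows for all $p$.

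\emph{Upper bound for $\alpha<1$.} From here on $\lambda=0$. Take $\phi=\ep_1\ep_2-q$ and $F=Q_{12}^{p-1}$ in \eqref{Eq:first}, with $p$ even. By \eqref{Eq:I2} and \eqref{Eq:GG},
\[
(1-\alpha)\nu(Q_{12}^p)\le C\big(s_{p+1}^{p+1}+N^{-1}s_p^{p-2}\big).
\]
Lemma \ref{L:Tail} lets us absorb the first term on the right, and so $s_p\le CN^{-1/2}$.

\emph{Lower bounds.} Let $\phi=(\ep_1-\ep_2)(\ep_3-\ep_4)$ and $\bar\phi^-=\bar\phi-\phi/N$. By symmetry between sites, $\nu(\bar\phi^2)=\nu(\phi^2)/N+\nu(\phi\bar\phi^-)$. By \eqref{Eq:cav}, \eqref{Eq:compare} and \eqref{Eq:I1},
\[
\nu(\phi\bar\phi^-)=\alpha\,\nu_0\big((\bar\phi^-)^2\big)+O(s_3^3)=\alpha\,\nu(\bar\phi^2)+O(s_3^3+s_1/N).
\]
Since $\nu(\phi^2)\ge cI[\phi^2]>0$ and $s_1\to0$, for large $N$ we get
\[
(1-\alpha)s_2^2+s_3^3\ge c/N .
\]
For $\alpha=1$ this is the analogue of Chatterjee's zero field bound \cite[Proposition 11.7.6]{Tal}. In both cases it gives $\|Q_{12}\|_3\ge cr_N$. Finally $\|Q_{12}\|_3\le\|Q_{12}\|_1^{1/9}\|Q_{12}\|_4^{8/9}$, so the upper bound for $p=4$ yields $\|Q_{12}\|_1\ge cr_N$.
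\end{proof}

\section{The Stein Identity for the Energy and Magnetization}\label{S:Stein}

We now prove Theorem \ref{T:Stein}, with $\lambda=0$. The combination of integration by parts and the cavity method is that of \cite{CC}. The difference is that we solve only for the row sums $L_a$, rather than for every overlap. This requires only $\theta>0$, which remains true on the AT line.

Let $\la\cdot\ra_-$ be the Gibbs average for the first $N-1$ spins with the last site removed. Under $\E\la\cdot\ra_-$ the field $\ell_N$ is a centered Gaussian of variance $1-1/N$, and
\begin{equation}\label{Eq:field}
\nu(f(\ell_N))=\E\,\frac{\la f(\ell_N)\cosh(\beta\ell_N+h)\ra_-}{\la\cosh(\beta\ell_N+h)\ra_-}.
\end{equation}
The denominator is at least one, so each moment of $\ell_N$ under $\nu$ is bounded.

\begin{proof}[Proof of Theorem \ref{T:Stein}]
Let $\omega=1+\|\XX^1\|_2$. We write $\approx$ for equality up to an error $Cn^C\|F\|_*\,\omega\,\delta_N$. All errors below are estimated in the same way. We bound $F$ and its derivatives by $\|F\|_*(1+\sum_{a=1}^n|x^a|)$, and then use \eqref{Eq:compare}, H\"older's inequality, Theorem \ref{T:Overlap} and the moments of $\ell_N$. Thus \eqref{Eq:compare} is applied only to functions of a bounded number of replicas. Each replica sum has total absolute weight $O(n)$, so the dependence on $n$ is polynomial. Note also that $N^{-1/2}\le r_N\le\delta_N$.

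Let $\partial^e_a,\partial^m_a$ be the two components of $\nabla_a$, taken to be zero for $a>n$. For $a\ge1$ define
\[
(\mathsf e_a,\mathsf m_a)=\nu(\XX^aF),\qquad\mathsf u_a=\sqrt N\,\nu(L_aF),\qquad
\mathsf d^e_a=\nu(\partial^e_aF),\qquad\mathsf d^m_a=\nu(\partial^m_aF).
\]
These sequences are constant for $a>n$. On such sequences let $\iota$ act by
\[
(\iota\mathsf x)_a=\sum_b\mathsf x_b=\mathsf x_1+\dots+\mathsf x_n-n\mathsf x_{n+1}.
\]
Then $\iota^2=0$, in agreement with our earlier notation.

The covariance of $E_N(\sigma^a)$ and $E_N(\sigma^b)$ for fixed configurations is $(NR_{ab}^2-1)/2$. Integration by parts gives
\[
\nu\Big(\frac{E_N(\sigma^a)}{\sqrt N}F\Big)=\frac12\sum_{b=1}^n\nu\big((R_{ab}^2-N^{-1})\partial_b^eF\big)+\frac{\beta\sqrt N}2\,\nu\Big(F\sum_bR_{ab}^2\Big).
\]
Since $\sum_bR_{ab}^2=1-q^2+2qL_a+\sum_bQ_{ab}^2$, we obtain
\begin{equation}\label{Eq:e}
\mathsf e\approx\tfrac12(1-q^2+\iota q^2)\,\mathsf d^e+\beta q\,\mathsf u .
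\end{equation}

To treat $\mathsf m$ and $\mathsf u$, put
\[
\phi_a^1=\ep_a-q_1,\qquad\phi_a^2=\sum_{c\ne a}(\ep_a\ep_c-q)=\ep_a\sum_c\ep_c-(1-q),
\]
so that $\sqrt N\,\bar\phi^1_a=\MM(\sigma^a)$ and $\bar\phi_a^2=L_a$. Let $\ell^b=\ell_N(\sigma^b)$. A superscript $-$ on $F$ or its derivatives means evaluation at the points $\XX^b-N^{-1/2}\ep_b(\ell^b,1)$. These points involve neither the last spins nor the $g_{iN}$. For $\phi$ with $I[\phi]=0$, symmetry between sites and Taylor's theorem give
\[
\sqrt N\,\nu(\bar\phi F)\approx\sqrt N\,\nu(\phi F^-)+\sum_{b=1}^n\nu\big(\phi\,\ep_b(\ell^b\partial_b^eF^-+\partial_b^mF^-)\big).
\]
We have $\nu_0(\phi F^-)=0$, so \eqref{Eq:cav} yields
\[
\sqrt N\,\nu(\phi F^-)\approx\beta^2\sqrt N\,\nu_0(F^-I[\phi\cS^-])\approx\beta^2\sqrt N\,\nu(F\,I[\phi\cS]).
\]
Similarly, $\nu(\phi\,\ep_b\,\partial_b^mF^-)\approx I[\phi\phi_b^1]\,\mathsf d_b^m$. Integration by parts in the $g_{iN}$ gives
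\begin{align*}
\nu(\phi\,\ep_b\ell^b\partial_b^eF^-)&=\beta\,\nu\Big(\phi\,\partial_b^eF^-\sum_c\ep_b\ep_c\big(R_{bc}-\ep_b\ep_c/N\big)\Big)\\
&\approx\beta\,I[\phi\,(1-q^2+q\phi_b^2)]\,\mathsf d_b^e=\beta q\,I[\phi\phi_b^2]\,\mathsf d_b^e .
\end{align*}
Altogether,
\begin{equation}\label{Eq:phi}
\sqrt N\,\nu(\bar\phi F)\approx\beta^2\sqrt N\,\nu(F\,I[\phi\cS])+\sum_b\big(\beta q\,I[\phi\phi_b^2]\,\mathsf d_b^e+I[\phi\phi_b^1]\,\mathsf d_b^m\big).
\end{equation}
By linearity this applies to $\phi^2_a$ as well as to $\phi^1_a$.

It remains to compute the coefficients. Given $Y$, the mean of $\ep_a\ep_b$ is $1+(\mathbf 1_{a=b}-1)\chi$, and inserting a factor $\sum_c\ep_c$ differentiates a conditional mean in $Y$. Hence $I[\phi_a^i\phi_b^j]$ is the kernel of the operator $\sG_{ij}$, where $\iota$ has the constant kernel $1$. By symmetry there are numbers $x_i,y_i$ such that
\[
I[\phi_a^i\ep_b\ep_c]=x_i(\mathbf 1_{a=b}+\mathbf 1_{a=c})+y_i\qquad(b\ne c).
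\]
It follows that $I[\phi_a^i\cS]=x_iL_a+y_iL/2$. Summing the last display over $c\ne b$ gives $\sG_{i2}=-2x_i+\iota(x_i-y_i)$, and therefore $\beta^2(x_i+\iota y_i/2)=-\sA\sG_{i2}$. So \eqref{Eq:phi} reads
\begin{align*}
\mathsf m&\approx-\sA\sG_{12}\mathsf u+\beta q\,\sG_{12}\mathsf d^e+\sG_{11}\mathsf d^m,\\
\mathsf u&\approx-\sA\sG_{22}\mathsf u+\beta q\,\sG_{22}\mathsf d^e+\sG_{12}\mathsf d^m .
\end{align*}
The second equation gives $\mathsf u\approx\Theta^{-1}(\beta q\,\sG_{22}\mathsf d^e+\sG_{12}\mathsf d^m)$. Substituting into the first equation and into \eqref{Eq:e} produces the matrix \eqref{Eq:C}.

This proves the theorem with an extra factor $\omega$ in the error. Taking $n=1$ and $F$ a coordinate function gives $\omega^2\le C\omega$, so $\omega$ is bounded.
\end{proof}

Linear choices of $F$ show that
\begin{equation}\label{Eq:var}
\nu\big((X-\la X\ra)^2\big)\to\sigma_Q^2,\qquad\E\la X\ra^2\to\sigma_D^2 .
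\end{equation}
In particular $\sigma_D^2\ge0$. The following is proved in Section \ref{S:Proofs}.

\begin{lemma}\label{L:Pos}
For every $w\ne0$ we have $\sigma_Q^2>0$.
\end{lemma}

\section{Proofs of Theorems \ref{T:Full} and \ref{T:Sharp}}\label{S:Full}

\begin{proof}[Proof of Theorem \ref{T:Full} (1) and (3)]
Let $X^a=X(\sigma^a)$, $\bar X=n^{-1}\sum_{a=1}^nX^a$ and $v^2=\sigma_D^2+\sigma_Q^2/n$. For a $1$-Lipschitz function $u$, the Stein equation
\[
v^2f'(x)-xf(x)=u(x)-\E u(z_v)
\]
has a solution with $\|f\|_\infty\le2$, $\|f'\|_\infty\le1/v$ and $\|f''\|_\infty\le2/v^2$; see \cite[Lemma 2.4]{CGS}. Apply Theorem \ref{T:Stein} to $F=f(\bar X)$ and average over $a$. Since $v^2\ge\sigma_Q^2/n$, we get
\[
\WW_1(\bar X,z_v)\le Cn^C\delta_N .
\]
The case $n=1$ is (1). By \eqref{Eq:var}, $\|\bar X-\la X\ra\|_2\le Cn^{-1/2}$. Also $\WW_1(z_v,z_{\sigma_D})\le Cn^{-1/2}$. Taking $n$ to be a small power of $N$ proves (3).
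\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Full} (2)]
We make the characteristic function argument of \cite{CC} quantitative. Let $\varphi(t)=\la e^{it(X-\la X\ra)}\ra$. In terms of four replicas,
\[
\E|\varphi'(t)+\sigma_Q^2t\varphi(t)|^2=\nu\big((X^1-X^2-i\sigma_Q^2t)F\big),\qquad
F=e^{it(X^1-X^3)}(X^3-X^4+i\sigma_Q^2t).
\]
Apply Theorem \ref{T:Stein} to the real and imaginary parts of $F$, with $a=1$ and $a=2$, and subtract. The terms containing $\fC_D$ cancel, and
\[
\nu\big((X^1-X^2)F\big)=i\sigma_Q^2t\,\nu(F)+O\big((1+|t|)^3\delta_N\big).
\]
Solving the differential equation for $\varphi$, we find for $t\ge0$ that
\[
\E\big|\varphi(t)-e^{-\sigma_Q^2t^2/2}\big|\le C\sqrt{\delta_N}\int_0^te^{-\sigma_Q^2(t^2-u^2)/2}(1+u)^{3/2}\,du\le C\sqrt{\delta_Nt}.
\]
By Esseen's smoothing inequality with cutoff $t_0$, the expected Kolmogorov distance is at most $C(\sqrt{\delta_Nt_0}+1/t_0)$. Choose $t_0=\delta_N^{-1/3}$.
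\end{proof}

For the lower bound we need one more fact, whose proof is also deferred.

\begin{lemma}\label{L:Trans}
If $\alpha=1$, then $\partial_\beta\alpha>0$, $\partial_h\alpha<0$ and $\beta\partial_\beta\alpha+h\partial_h\alpha>0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T:Sharp}]
(1) Put $\mu_j=\nu(Q_{12}^j)$ and $\lambda=0$. By Theorem \ref{T:Overlap}, both $\Er_2(0)$ and $\Er_1(1)$ are $O(1/N)$. We apply \eqref{Eq:second} with $F=1$ to
\[
\ep_1\ep_2-q=(\tau^2-q)+\tau(\de_1+\de_2)+\de_1\de_2\qquad\text{and}\qquad\ep_1-q_1=(\tau-q_1)+\de_1 .
\]
In the first order terms, $\nu(L_1)=-\mu_1$ and $\nu(L)=0$. In the second order terms we use \eqref{Eq:I3} and
\[
I[\dot\cS^2\mid Y]=\tfrac12\chi^2\sum_{a,b}Q_{ab}^2,\qquad I[\de_1\dot\cS^2\mid Y]=-2\tau\chi^2\sum_bQ_{1b}^2 .
\]
The two sums here have means $0$ and $-\mu_2$. By \eqref{Eq:GG} with $F=Q_{12}$, the sum in \eqref{Eq:I3} has mean $-2\nu(Q_{12}Q_{13})=-\mu_2+O(1/N)$. Since $(\chi^2)'=-4\tau\chi^2$ and $(\chi^2)''=16\tau^2\chi^2-4\chi^3$, we obtain
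\begin{align*}
\theta\mu_1&=\tfrac14\beta^4\,\E(\chi^2)''\,\mu_2+O(1/N),\\
\nu(\MM)/\sqrt N&=\tfrac12\beta^2\,\E\chi'\,\mu_1-\tfrac14\beta^4\,\E(\chi^2)'\,\mu_2+O(1/N).
\end{align*}
Integration by parts gives exactly $\nu(\EE)/\sqrt N=-\beta q\mu_1-\frac12\beta\mu_2$.

On the other hand, the variance $t=\beta^2q$ of $Y$ solves $t=\beta^2(1-\E\chi)$. Implicit differentiation gives
\begin{equation}\label{Eq:dt}
\nabla t=\theta^{-1}\big(2\beta q,\,-\beta^2\E\chi'\big),\qquad
\nabla\alpha=\big(2\alpha/\beta,\ \beta^2\E(\chi^2)'\big)+\tfrac12\beta^2\,\E(\chi^2)''\,\nabla t .
\end{equation}
Comparing these formulas at $\alpha=1$ proves \eqref{Eq:mean}. The remaining claims follow from $\WW_1(X,z_{\sigma_A})\ge|\nu(X)|$, the lower bound in Theorem \ref{T:Overlap}, and Lemma \ref{L:Trans}.

(2) The variable $\MM$ takes values in a translate of $2N^{-1/2}\mathbb Z$. Use the distance to this set as the test function.

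(3) The $\beta$-derivative of $N^{-1}\E\log\sum_\sigma e^{H_N}$ is $\nu(E_N)/N$, which lies in $[0,\beta/2]$. By assumption it converges to $\frac\beta2(1-q^2)=\partial_\beta\mathcal P$ for almost every $\beta<\beta_1$. Integrating from $\beta=0$ shows that the free energy at $\beta_1$ converges to $\mathcal P$. By \cite{Ton}, the limit is strictly less than $\mathcal P$ when $\alpha>1$.
\end{proof}

\section{Proofs of Lemmata}\label{S:Proofs}

\begin{proof}[Proof of Lemma \ref{L:Tail}]
We use the Guerra--Talagrand bound for two coupled replicas \cite[Chapters 13 and 14]{Tal}, as \cite{KN} does for $\alpha<1$. We give the argument in order to cover $\alpha=1$.

For $u\in[-1,1]$ let $v=\max(|u|,q)$ and $u_0=\sgn(u)\min(|u|,q)$. Let $(z^1,z^2)$ be a centered Gaussian pair with covariance matrix $A$, and independently let $(\zeta^1,\zeta^2)=\sqrt{v-q}\,(z',\sgn(u)z')$. The sum of the two pairs has covariance $B$, where
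\[
A=\begin{pmatrix}q&u_0\\u_0&q\end{pmatrix},\qquad B=\begin{pmatrix}v&u\\u&v\end{pmatrix}.
\]
Take an independent copy of these variables at each site. For a possible value $u$ of the overlap, put
\[
\mathcal Z_t(u)=\sum_{R_{12}=u}\exp\sum_{a=1}^2\Big(\beta\sqrt t\,E_N(\sigma^a)+\sum_{i=1}^N\big(h+\beta\sqrt{1-t}\,(z_i^a+\zeta_i^a)\big)\sigma_i^a\Big).
\]
Let $\psi(t)=\frac2N\E\log\E'\mathcal Z_t(u)^{1/2}$, where $\E'$ integrates the $\zeta$'s only. Integration by parts gives
\[
\psi'(t)=\frac{\beta^2}4\Big(2-4v-2u^2-\tfrac12\mathbf E_1\big[|\mathbf R|^2-2B\cdot\mathbf R\big]-\tfrac12\mathbf E_0\big[|\mathbf R|^2-2A\cdot\mathbf R\big]\Big).
\]
Here $\mathbf R$ is the $2\times2$ matrix of overlaps between two constrained pairs, with the Euclidean norm and inner product. The averages $\mathbf E_1$ and $\mathbf E_0$ are taken under probability measures, in which the two pairs have the same $\zeta$ and conditionally independent $\zeta$'s respectively. Completing the squares and using $v^2+u_0^2=u^2+q^2$, we get $\psi'\le\frac12\beta^2(1-2v+q^2)$.

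At $t=0$ we remove the constraint with a multiplier $\mu\in\R$. With $Y^a=h+\beta(z^a+\zeta^a)$, this shows that $N^{-1}\E\log\mathcal Z_1(u)$ is at most
\begin{multline*}
\Psi(u,\mu)=\tfrac12\beta^2(1-2v+q^2)-\mu u\\
+2\,\E\log\E'\big(4\cosh Y^1\cosh Y^2\cosh\mu+4\sinh Y^1\sinh Y^2\sinh\mu\big)^{1/2}.
\end{multline*}
The Cauchy--Schwarz inequality for $\E'$ gives $\Psi(u,0)\le2\mathcal P$. We claim that $\inf_\mu\Psi(u,\mu)<2\mathcal P$ for every $u\ne q$.
\begin{itemize}
\item If $u>q$, then $\partial_\mu\Psi(u,0)=\E_u\tanh^2-u\ne0$ by Proposition \ref{P:Lop} (b).
\item If $|u|\le q$, then $\partial_\mu\Psi(u,0)=\E[\tanh Y^1\tanh Y^2]-u$. This vanishes at $u=q$. On $(-q,q)$ its derivative is $\beta^2\E[\sech^2Y^1\sech^2Y^2]-1<\alpha-1\le0$. So it is non-zero on $[-q,q)$.
\item If $u<-q$, then $Y^1+Y^2=2h\ne0$, so $\cosh Y^1/\cosh Y^2$ is not constant in $z'$. The Cauchy--Schwarz inequality is then strict.
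\end{itemize}
Since $\Psi$ is continuous, the gap is uniform on the compact set $|u-q|\ge\eta$. The logarithms of $\mathcal Z_1(u)$ and of the partition function are $C\sqrt N$-Lipschitz in the couplings. Gaussian concentration, Proposition \ref{P:Lop} (a) and a union bound over $u$ now give $\nu(|Q_{12}|\ge\eta)\le Ce^{-cN}$.

Since $|T|\le4$, equation \eqref{Eq:loc} gives $\nu(|Q_{11'}|\ge\eta)\le Ce^{(4\lambda-c)N}$. Hence, for large $N$,
\[
s_{p+1}^{p+1}\le C_p\,\eta\,s_p^p+Ce^{(4\lambda-c)N}.
\]
As $s_p^p\ge N^{-p}$ and $\eta$ is arbitrary, the second claim follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:Cav}]
By H\"older's inequality and \eqref{Eq:compare}, a monomial of degree $k$ in the $Q$'s or $Q^-$'s has absolute mean $O(s_k^k)$ under every $\nu_t$. Exchanging $Q$ and $Q^-$ in such a monomial costs $O(N^{-1}s_{k-1}^{k-1})$.

Let $F^-=F(Q^-)$. By symmetry between sites,
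\[
\nu(F\bar\phi)=\nu(F\phi)=\nu(F^-\phi)+O(N^{-1}s_{d-1}^{d-1}).
\]
Expand $\nu_t(F^-\phi)$ at $t=0$ using \eqref{Eq:cav}, and replace the law of the last spins by $I$ at a cost $O(\lambda s_d^d)$. The term of order zero vanishes. For $j=1,2$ we get
\begin{equation}\label{Eq:Taylor}
\nu(F\bar\phi)=\sum_{i=1}^j\frac{\beta^{2i}}{i!}\,\nu_0\big(F^-I[\phi(\cS^-)^i]\big)+O(\Er_j(d)).
\end{equation}
In the term $i=j$ we may replace $\nu_0$ by $\nu$ and $Q^-$ by $Q$ within the same error. For $j=1$ this proves \eqref{Eq:first}.

Take $\phi=\ep_a\ep_b-q$ in \eqref{Eq:first}, use \eqref{Eq:I2}, and sum over $b\ne a$. Since $\sum_{b\ne a}(L_a+L_b)=L-2L_a$, we find
\[
\theta\,\nu(FL_a)=\theta_1\nu(FL)+O(\Er_1(d))
\]
for some constant $\theta_1$. Summing over $a$ and using $\sum_a1=0$ gives $\theta\,\nu(FL)=O(\Er_1(d))$. Now \eqref{Eq:GG} follows from \eqref{Eq:theta}.

Finally take $j=2$ in \eqref{Eq:Taylor}. To pass from $\nu_0$ to $\nu$ in the term $i=1$, we expand it once more by \eqref{Eq:cav}. This yields
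\[
\nu(F\bar\phi)=\beta^2\nu(F\,I[\phi\cS])+\beta^4\nu\Big(F\big(\tfrac12I[\phi\cS^2]-I[\phi\cS]\,I[\cS]\big)\Big)+O(\Er_2(d)).
\]
We have $I[\cS]=qL/2$. By \eqref{Eq:split}, every term of $I[\phi\cS^2]-I[\phi\dot\cS^2]$ also contains a factor $L_a$. By \eqref{Eq:GG} in degree $d+1$, all such terms contribute $O(\Er_1(d+1))=O(\Er_2(d))$. This proves \eqref{Eq:second}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:Pos}]
Write $w=(w_1,w_2)$ and put
\[
u_i=w_1\ell_i+w_2,\qquad\xi_i=u_i\big(\sigma_i-\tanh(\beta\ell_i+h)\big),\qquad\Xi=N^{-1/2}\sum_{i=1}^N\xi_i .
\]
Under $\la\cdot\ra$, the variable $\xi_i$ is orthogonal to every function that does not involve $\sigma_i$. One such function is $X-N^{-1/2}u_i\sigma_i$. Let $\mathsf c=\cosh(\beta\ell_N+h)$. By \eqref{Eq:field} and the Cauchy--Schwarz inequality,
\[
\nu\big((X-\la X\ra)\Xi\big)=\nu(u_N^2\mathsf c^{-2})=\E\frac{\la u_N^2\mathsf c^{-1}\ra_-}{\la\mathsf c\ra_-}\ge\frac{\big(\E\la|u_N|\mathsf c^{-1/2}\ra_-\big)^2}{\E\la\mathsf c\ra_-}\ge c>0 .
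\]
By \eqref{Eq:var}, it now suffices to bound $\nu(\Xi^2)=\nu(\xi_1^2)+(N-1)\nu(\xi_1\xi_2)$. The first term is bounded.

For the second, regard $\la\xi_1\xi_2\ra$ as a function $f(\gamma)$ of $\gamma=g_{12}/\sqrt N$. When $\gamma=0$, the variable $\xi_1$ does not involve $\sigma_2$, so $f(0)=0$. Direct differentiation gives
\[
|f'(\gamma)|+|f''(\gamma)|\le Ce^{C|\gamma|}\big\la(1+|\ell_1|)(1+|\ell_2|)\big\ra\big|_{\gamma=0}.
\]
The last factor is independent of $\gamma$, and it has bounded mean by the argument following \eqref{Eq:field}. Since $\gamma$ is a centered Gaussian of variance $1/N$, Taylor's theorem gives $|\nu(\xi_1\xi_2)|\le C/N$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:Trans}]
The calculation for the first two inequalities follows the appendix of \cite{Lop}. Let $t=\beta^2q$ and $B=\E[\tau^2\chi]$. For $i=1,2$ let $b_i=\E[\tau\chi^i]$ and $U_i=\E[Y\tau\chi^i]$. Since $y\sech^2y<\tanh y$ for $y>0$, we have $0<U_1<q$ and $0<U_2<B$.

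Let $f$ be the density of $Y$, and let $\pi(dy)=\tanh y\,\sech^2y\,(f(y)+f(-y))\,dy$ on $(0,\infty)$. Then
\[
b_i=\int(\sech^2y)^{i-1}\tanh(hy/t)\,\pi(dy)>0,\qquad U_i=\int(\sech^2y)^{i-1}\,y\,\pi(dy).
\]
The function $y/\tanh(hy/t)$ is increasing and $\sech^2y$ is decreasing. Chebyshev's association inequality therefore gives $b_1U_2\le b_2U_1$.

We have $q(\alpha-1)=\Phi(t,h)$, where $\Phi=t\,\E\chi^2-\E\tau^2$ is regarded as a function of the variance and mean of $Y$. Gaussian integration by parts gives
\[
\partial_t\Phi=2(B-U_2+hb_2),\qquad\partial_h\Phi=-2b_1-4tb_2,\qquad U_1=hb_1+t\,\E\chi^2-2tB .
\]
On the AT line $t\,\E\chi^2=q$ and $\theta=2\beta^2B$. By \eqref{Eq:dt}, $\beta\partial_\beta t=q/B$ and $\partial_ht=b_1/B$. Therefore
\begin{align*}
\tfrac12qB\,\beta\partial_\beta\alpha&=q(B-U_2+hb_2)>0,\\
\tfrac12qB\,\partial_h\alpha&=-b_1U_2-b_2(q-U_1)<0,\\
\tfrac12qB\,(\beta\partial_\beta\alpha+h\partial_h\alpha)&=q(B-U_2)+h(b_2U_1-b_1U_2)>0 .\qedhere
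\end{align*}
\end{proof}

\end{document}
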